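\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title{Realizing Surface Groups in Non-Archimedean Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a non-Archimedean local field and $\Gamma$ be any uniform lattice in $\SL_d(k)$ with $d\geq 8$. We show that $\Gamma$ contains an undistorted copy of the fundamental group of a closed surface of genus two. The same holds for every lattice in every simple $p$-adic group of rank at least $18$.
\end{abstract}
\maketitle

\section{Introduction}
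A surface group is the fundamental group of a closed orientable surface $S_g$ with $g\geq 2$. Whether a given lattice contains such a group is known as the surface subgroup problem. J. Kahn and V. Markovic solved it for uniform lattices in $\mathrm{PSL}_2(\mathbb{C})$ \cite{KM}, and U. Hamenst\"adt for uniform lattices in most other Lie groups of rank one \cite{Ha}. In higher rank, J. Kahn, F. Labourie and S. Mozes proved the following:

\begin{theorem}\cite{KLM}
Every uniform lattice in a center-free complex semisimple Lie group contains a surface group.
\end{theorem}

Their method covers many real groups too, and the case of $\mathrm{PSL}_n(\mathbb{R})$ with $n>3$ was settled very recently in \cite{G2}. Over a non-Archimedean field, uniform lattices of rank one are virtually free \cite{Se}, so the problem begins in rank two:

\begin{question}\label{q1}
Let $k$ be a non-Archimedean local field and $\mathbf{G}$ be an absolutely almost simple $k$-group of $k$-rank at least $2$. Does every uniform lattice in $\mathbf{G}(k)$ contain a surface group?
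\end{question}

We have found no case of this question answered in the literature. The subgroups in \cite{KLM} and \cite{G2} are Anosov. No surface group is Anosov over $k$, because its boundary map would embed a circle in a totally disconnected flag variety. The closest non-Archimedean work concerns actions of surface groups on products of locally finite trees, a subject initiated by D. Fisher, M. Larsen, R. Spatzier and M. Stover \cite{FLSS}; see \cite{Br,Bu} for recent results.

Here we answer Question \ref{q1} for $p$-adic groups in all large ranks.

\begin{theorem}\label{main1}
Let $k$ be a finite extension of $\mathbb{Q}_p$ and $\mathbf{G}$ be an absolutely almost simple $k$-group of $k$-rank at least $18$. Then every lattice in $\mathbf{G}(k)$ contains an undistorted subgroup isomorphic to $\pi_1(S_2)$.
\end{theorem}

Passing to covers of $S_2$ gives every other genus. For special linear groups we need a smaller rank and no hypothesis on the characteristic:

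\begin{theorem}\label{main2}
Let $k$ be any non-Archimedean local field, $D$ be a finite dimensional central division algebra over $k$, and $d\geq 8$. Then every uniform lattice in $\SL_d(D)$, or in $\PGL_d(k)$, contains an undistorted subgroup isomorphic to $\pi_1(S_2)$.
\end{theorem}

The two theorems are proved together, in two parts. Section \ref{part1} shows that a once-punctured torus of a particular shape can be doubled inside any uniform lattice containing it. Section \ref{part2} shows that every uniform lattice contains such a torus.

The starting point is B. Jeon's realization of trace fields \cite{J}. He obtains a closed surface with prescribed arithmetic by doubling a once-punctured torus. Doubling does not enlarge the trace field, so his problem reduces to the choice of a few parameters for a free group. We put the lattice in the place of the trace field. Mixing provides the torus, and an element of the lattice commuting with the boundary takes the place of the reflection. Doubling by a centralizing element goes back to G. Baumslag \cite{Ba}. It was used in real lattices in \cite{EZ} and, together with a dynamical construction of the torus, in \cite{G2}.

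The new part is the proof of injectivity. We give the boundary of the torus three leading eigenvalues of equal absolute value, and we prescribe the valuations of certain matrix coefficients. Each step in the evaluation of a word then involves sums of two terms, and a calculation with residue classes shows that the two terms never have the same size. The small shifts in that calculation play the role of the unit shear in \cite{KM}.

\section{Preliminaries}\label{pre}

Let $\pi$ be a uniformizer of $k$ and $q$ be the order of the residue field. We write $|x|=q^{-\val x}$ with $\val\pi=1$, and extend this to every finite dimensional division algebra over $k$. All logarithms are to the base $q$. The letter $\sigma$ denotes a sign $+$ or $-$.

\subsection{Groups and Lattices}\label{groups}
Let $D$ be a finite dimensional division algebra over $k$ and $V$ be a finite dimensional right $D$-vector space. We work with a group $G\subset\mathrm{GL}(V)$ of one of two kinds.

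\smallskip
\noindent\textbf{Case A.} $G=\SL_d(D)$ and $V=D^d$, with $d\geq 8$.

\smallskip
\noindent\textbf{Case B.} The field $k$ has characteristic zero, $D$ has a $k$-linear involution, and $V$ has a nondegenerate $\epsilon$-hermitian form $B$ of Witt index at least $18$, where $\epsilon=\pm1$. The group $G$ is generated by the unipotent isometries of $B$.

\smallskip
In Case A we put $\epsilon=-1$. In Case B the group $G$ is normal in the isometry group and has finite index in the special isometry group \cite[I.2.3]{M}. In particular, if $\chi$ is a cocharacter of the isometry group defined over $k$, then some positive power of $\chi(\pi)$ lies in $G$.

\begin{lemma}\label{lattice}
Let $\Gamma$ be a uniform lattice in $G$.
\begin{enumerate}
\item[(a)] For each compact open subgroup $K$, we have $\Gamma\cap KgK\neq\emptyset$ for all $g$ outside a compact subset of $G$.
\item[(b)] Let $w\in\Gamma$, and let $t_1\in G$ be a polynomial in $w$ with coefficients in $k$. Then $\Gamma$ contains elements $t_1^m\zeta$ such that $\zeta$ commutes with $w$, with $m$ arbitrarily large and $\zeta$ arbitrarily close to $1$.
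\end{enumerate}
\end{lemma}
\begin{proof}
By the Howe--Moore theorem \cite{HM}, the matrix coefficients of a unitary representation of $G$ without invariant vectors vanish at infinity. Hence the action on $\Gamma\backslash G$ is mixing, and $\Gamma Kg$ meets $\Gamma K$ for all $g$ outside a compact set. This is (a).

For (b), write $t_1^m=\gamma_mc_m$ with $\gamma_m\in\Gamma$ and $c_m$ in a compact set. The elements $\gamma_m^{-1}w\gamma_m=c_mwc_m^{-1}$ are bounded and lie in $\Gamma$. So along a subsequence they are constant and $c_m$ converges. For $m<m'$ in this subsequence, the element
\[
\gamma_{m'}\gamma_m^{-1}=t_1^{m'}(c_{m'}^{-1}c_m)t_1^{-m}
\]
commutes with $w$. Therefore $\zeta=c_{m'}^{-1}c_m$ commutes with $w$ and with $t_1$, and $t_1^{m'-m}\zeta\in\Gamma$.
\end{proof}

\subsection{Turn Matrices}\label{turns}
Choose units $\lambda_+,\lambda_-$ of $k$ such that $1,\lambda_+^6,\lambda_-^6$ are distinct. In the basis $e_0,e_+,e_-$ of $k^3$, let
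\[
L_0=\begin{pmatrix}1&0&0\\0&\lambda_+&0\\0&0&\lambda_-\end{pmatrix},\qquad
R_0=\begin{pmatrix}\rho&\pi^9&\pi^{11}\\ \pi^9&0&\pi^7\\ \pi^{11}&\pi^7&0\end{pmatrix}.
\]
Here $\rho$ is the unique solution of the linear equation $\det(L_0+R_0)=0$. It satisfies $\rho\equiv-1\pmod\pi$. Both matrices are symmetric and invertible. By Hensel's lemma, $R_0$ has a simple eigenvalue $\tau$ which is a unit of $k$, with an eigenvector $p\equiv e_0\pmod\pi$. Its other eigenvalues have absolute value less than $1$.

Put $\mu_+=9$, $\mu_-=11$ and $N=13$. The remaining data depend on the case:
\[
\begin{array}{c|ccccccc}
 & r & L & R & a_\sigma & b_\sigma & \nu_\sigma & N'\\ \hline
\text{Case A} & 3 & L_0 & R_0 & e_\sigma & p & 0 & 0\\
\text{Case B} & 9 & L_0\otimes R_0 & R_0\otimes L_0 & e_\sigma\otimes p & p\otimes e_{-\sigma} & \mu_{-\sigma} & 13
\end{array}
\]
Thus $L$ and $R$ are symmetric $r\times r$ matrices, $a_\sigma$ is an eigenvector of $L$, and $b_\sigma$ is an eigenvector of $R$. The corresponding eigenvalues of $L^6$ and $R^6$ are simple and are units.

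A \emph{frame} is a family of $D$-linear maps $\iota_j:D^r\to V$ and $\kappa_j:V\to D^r$, indexed by $j\in\Z/3\Z$, such that
\begin{equation}\label{frame}
\kappa_j\iota_j=0,\qquad \kappa_j\iota_{j+1}=L,\qquad \kappa_j\iota_{j-1}=\pm R.
\end{equation}
Frames are constructed in Section \ref{part2}. Fix one, and put $Y_j=\iota_j\kappa_j$.

Let $\mathcal{O}$ be the valuation ring of $D$. By \eqref{frame}, each $\kappa_j$ maps $\sum_i\iota_i(\mathcal{O}^r)$ into $\mathcal{O}^r$. After adding a sufficiently small $\mathcal{O}$-lattice, we obtain an $\mathcal{O}$-lattice in $V$ with the same property. We give $V$ the associated maximum norm. Then all $\iota_j$ and $\kappa_j$ have operator norm at most $1$.

\subsection{The Once-Punctured Torus}
Let $\Theta$ be the graph with two vertices and three edges, labeled by $\Z/3\Z$ and all directed from the first vertex to the second. We order the edges cyclically by their labels at both vertices. The resulting ribbon graph has a single boundary component, of length $6$, so it is a spine of a once-punctured torus. Let $F=\pi_1(\Theta)$, acting on the universal covering tree $\mathcal{T}$.

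A \emph{line} is an oriented bi-infinite path in $\mathcal{T}$ along which the label increases by $1$ at each vertex. Lines are the lifts of the boundary. Two distinct lines are either disjoint, or they share exactly one edge and cross it in opposite directions. In the first case we call the shortest path between them their \emph{bridge}.

Fix a lift $x_0$ of the first vertex, and let $\ell_0$ be the line that leaves $x_0$ along the edge labeled $1$. Its stabilizer in $F$ is generated by the boundary element $w$, which moves it forward by $6$ edges. For $f\in F$ we write $|f|=\dist(x_0,fx_0)$.

Let $g_1,g_2,g_3\in G$. To an edge labeled $j$ we assign $g_j$ when it is crossed in its own direction, and $g_j^{-1}$ otherwise. Let $g(x,y)$ be the product, from left to right, along the geodesic from $x$ to $y$. Then $f\mapsto g(x_0,fx_0)$ is a homomorphism $F\to G$. We denote an element of $F$ and its image by the same letter, so that
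\[
w=g_1g_2^{-1}g_3g_1^{-1}g_2g_3^{-1}.
\]

Let $0<\delta<1$, let $h\geq30$ be an even integer, and put $\Lambda=\pi^{-h}$. We call the triple \emph{$(\delta,h)$-admissible} if
\begin{equation}\label{adm}
\|\Lambda^{-1}g_j-Y_j\|<\delta\quad\text{and}\quad\|\Lambda^{-1}g_j^{-1}-\epsilon Y_j\|<\delta\qquad(j=1,2,3).
\end{equation}
In that case $\|f\|\leq|\Lambda|^{|f|}$ for every $f\in F$.

\subsection{Doubling the Torus}
The double of the torus along its boundary is $S_2$, and
\[
\pi_1(S_2)=F*_{\langle w\rangle}F.
\]
If $t\in G$ commutes with $w$, we define $\Phi_t:\pi_1(S_2)\to G$ by $f\mapsto f$ on the first factor and $f\mapsto tft^{-1}$ on the second. If $g_1,g_2,g_3$ and $t$ lie in a lattice, then so does the image of $\Phi_t$.

\subsection{Matrix Coefficients of the Torus}
The next theorem contains everything we need to know about an admissible triple.

\begin{theorem}\label{coef}
There is $\delta>0$, depending only on the frame and the norm, such that the following holds for every $(\delta,h)$-admissible triple. To each line $\ell$, vertex $x\in\ell$ and sign $\sigma$ one can attach vectors $u_\sigma(\ell,x),v_\sigma(\ell,x)\in V$ and $D$-linear forms $u^*_\sigma(\ell,x),v^*_\sigma(\ell,x)$. They have norm at most $1$, depend only on the $F$-orbit of $(\ell,x)$, and have these properties.
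\begin{enumerate}
\item[(i)] If $y$ is the vertex following $x$ on $\ell$ then, up to units of $\mathcal{O}$,
\begin{align*}
g(x,y)u_\sigma(\ell,y)&=u_\sigma(\ell,x)\Lambda, & u^*_\sigma(\ell,x)g(x,y)&=\Lambda u^*_\sigma(\ell,y),\\
g(x,y)v_\sigma(\ell,y)&=v_\sigma(\ell,x)\Lambda^{-1}, & v^*_\sigma(\ell,x)g(x,y)&=\Lambda^{-1}v^*_\sigma(\ell,y).
\end{align*}
\item[(ii)] At $(\ell_0,x_0)$, the operators $P_\sigma=u_\sigma u_\sigma^*$ and $Q_\sigma=v_\sigma v_\sigma^*$ are projections of rank one, and they are polynomials in $w$ over $k$. The product of any two distinct ones is zero. In Case A we have $Q_+=Q_-$, and $\Lambda^{-6m}w^{-m}(1-Q_+)\to0$ as $m\to\infty$. In Case B all four are distinct, and the adjoint of $P_\sigma$ is $Q_{-\sigma}$.
\item[(iii)] Let $\ell\neq\ell'$ be lines. For $x\in\ell$, $y\in\ell'$ and $\xi,\xi'\in\{u,v\}$, put
\[
[\xi,\xi']_{x,y}=\log\big|\xi^*_{-\sigma}(\ell,x)\,g(x,y)\,\xi'_\sigma(\ell',y)\big|+\operatorname{wt}(\xi_{-\sigma})+\operatorname{wt}(\xi'_\sigma),
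\]
where $\operatorname{wt}(u_\pm)=\mu_\pm$ and $\operatorname{wt}(v_\pm)=\nu_\pm$. If the lines are disjoint and $x,y$ are the ends of their bridge, all four numbers equal $h\dist(x,y)$. If the lines share an edge, which $\ell'$ crosses from $y_0$ to $y_1$, then
\[
[u,u]_{y_1,y_1}=N,\qquad [v,v]_{y_0,y_0}=N',\qquad [u,v]_{y_1,y_0}=[v,u]_{y_0,y_1}=h.
\]
\end{enumerate}
\end{theorem}

The proof is a direct computation and is given in Section \ref{comp}. From now on $\delta$ is the constant of this theorem, and $u_\sigma,v_\sigma,u^*_\sigma,v^*_\sigma$ without arguments are taken at $(\ell_0,x_0)$.

\section{Proof of Theorems \ref{main1} and \ref{main2} (Part I)}\label{part1}

This section is devoted to the following statement.

\begin{theorem}\label{double}
Let $\Gamma$ be a uniform lattice in $G$ containing a $(\delta,h)$-admissible triple. Then there are $t\in\Gamma$ commuting with $w$, and constants $C_1,C_2>0$, such that
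\begin{equation}\label{growth}
\log\|\Phi_t(\gamma)\|\geq C_1|\gamma|-C_2\qquad\text{for all }\gamma\in\pi_1(S_2),
\end{equation}
where $|\gamma|$ is a word length. In particular $\Phi_t$ is injective and its image is undistorted in $\Gamma$.
\end{theorem}

Put $E=2h$, a multiple of $4$ which is at least $60$. If $u_\sigma^*z$ and $v_\sigma^*z$ are nonzero, we define the \emph{position} of a vector $z$ by
\[
s_\sigma(z)=\log|u^*_\sigma z|-\log|v^*_\sigma z|+\nu_\sigma-\mu_\sigma\pmod E.
\]
The proof has four steps. In \textbf{Step 1} we list two sets of permitted positions. In \textbf{Step 2} we show that an element of $F\setminus\langle w\rangle$ carries one set into the other without cancellation. In \textbf{Step 3} we choose $t$ so that every $t^{\pm1}w^i$ is close to an operator of rank two which preserves positions. In \textbf{Step 4} we evaluate a word from right to left.

\begin{proof}
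\textbf{Step 1.} Let $\theta_\sigma=2(\mu_\sigma-\nu_\sigma)$. So $(\theta_+,\theta_-)$ is $(18,22)$ in Case A and $(-4,4)$ in Case B. Define subsets of $\Z/E\Z$ as follows, where the progressions have step $4$:
\begin{align*}
\text{Case A:}\quad &S_+=\{-18,-5\}\cup\{4,8,\dots,E-20\}, & &S_-=\{-9,-4\}\cup\{-2,2,\dots,E-22\};\\
\text{Case B:}\quad &S_+=\{-9,4\}\cup\{17,21,\dots,E-11\}, & &S_-=-S_+.
\end{align*}

\begin{lemma}\label{sets}
For each sign $\sigma$, the following hold.
\begin{enumerate}
\item[(a)] $S_\sigma$ contains none of $0$, $-N$, $N'$.
\item[(b)] $S_\sigma$ contains $-\theta_\sigma$, $N-\theta_\sigma$ and $-N'-\theta_\sigma$.
\item[(c)] If $N'<s<E-N$ and $s\in S_\sigma$, then $-s-\theta_{-\sigma}\in S_{-\sigma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) are read off from the lists, using $4\mid E$. Consider (c) in Case A. The elements of $S_+$ in $(0,E-13)$ are $E-18$ and $4,\dots,E-20$. The map $s\mapsto-s-22$ sends them to $-4$ and $E-26,\dots,-2$. The elements of $S_-$ in that interval are $2,\dots,E-22$, and $s\mapsto -s-18$ sends them to $E-20,\dots,4$.

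In Case B the elements of $S_+$ in $(13,E-13)$ are $17,\dots,E-15$. For these $s+4\in S_+$, so $-s-4\in S_-$. The other sign is symmetric.
\end{proof}

\noindent\textbf{Step 2.} We now apply an element of the torus group.

\begin{lemma}\label{transport}
Let $f\in F\setminus\langle w\rangle$, and let $z=u_\sigma\alpha+v_\sigma\beta$ with $\alpha,\beta\neq0$ and $s_\sigma(z)\in S_\sigma$. Then
\begin{equation}\label{nocancel}
|\xi^*fz|=\max\big(|\xi^*fu_\sigma\alpha|,\,|\xi^*fv_\sigma\beta|\big)\qquad\text{for }\xi^*\in\{u^*_{-\sigma},v^*_{-\sigma}\},
\end{equation}
and $s_{-\sigma}(fz)\in S_{-\sigma}$.
\end{lemma}
\begin{proof}
Let $\ell=\ell_0$ and $\ell'=f\ell_0$, which are distinct. For each vertex $y$ put $z_y=g(y,fx_0)z$, so that $z_{x_0}=fz$. For $y\in\ell'$, Theorem \ref{coef}(i) gives
\[
z_y=u_\sigma(\ell',y)\alpha_y+v_\sigma(\ell',y)\beta_y.
\]
Define, for $y\in\ell'$ and $x\in\ell$,
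\begin{align*}
A_y&=\log|\alpha_y|-\mu_\sigma, & A^*_x&=\log|u^*_{-\sigma}(\ell,x)z_x|+\mu_{-\sigma},\\
B_y&=\log|\beta_y|-\nu_\sigma, & B^*_x&=\log|v^*_{-\sigma}(\ell,x)z_x|+\nu_{-\sigma}.
\end{align*}
A step forward along the relevant line lowers $A$ and $A^*$ by $h$, and raises $B$ and $B^*$ by $h$. Consequently, at any $y\in\ell'$ and $x\in\ell$,
\begin{equation}\label{pos}
s_\sigma(z)\equiv A_y-B_y,\qquad s_{-\sigma}(fz)\equiv A^*_x-B^*_x-\theta_{-\sigma}\pmod E.
\end{equation}
Each of the two coordinates of $z_x$ is a sum of two terms, one from $\alpha$ and one from $\beta$. Changing $x$ rescales both terms by the same factor. So it suffices to check at any one vertex of $\ell$ that their absolute values differ.

Suppose that the lines are disjoint, with bridge from $x$ to $y$. By Theorem \ref{coef}(iii), the two terms contribute $A_y+h\dist(x,y)$ and $B_y+h\dist(x,y)$, both to $A^*_x$ and to $B^*_x$. These numbers differ, since $0\notin S_\sigma$. This proves \eqref{nocancel} and gives $A_x^*=B_x^*$. Thus $s_{-\sigma}(fz)\equiv-\theta_{-\sigma}$, which lies in $S_{-\sigma}$.

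Suppose next that $\ell'$ crosses a common edge from $y_0$ to $y_1$. Put $A=A_{y_0}$, $B=B_{y_0}$ and $s=A-B$. Then $A_{y_1}=A-h$, and Theorem \ref{coef}(iii) yields
\[
A^*_{y_1}=\max(A-h+N,\;B+h),\qquad B^*_{y_0}=\max(A,\;B+N').
\]
The entries of each maximum differ, because $s\neq E-N$ and $s\neq N'$ by Lemma \ref{sets}(a). This justifies both formulas and proves \eqref{nocancel}. Since $y_0$ follows $y_1$ on $\ell$, we have $B^*_{y_1}=B^*_{y_0}-h$. Hence
\[
A^*_{y_1}-B^*_{y_1}=\max(s+N,E)-\max(s,N')=
\begin{cases}
E-N'&\text{if }s<N',\\
E-s&\text{if }N'<s<E-N,\\
N&\text{if }s>E-N.
\end{cases}
\]
In each case \eqref{pos} and Lemma \ref{sets}(b),(c) show that $s_{-\sigma}(fz)\in S_{-\sigma}$.
\end{proof}

Call $f\in F\setminus\langle w\rangle$ \emph{short} if $x_0$ and $fx_0$ lie within distance $6$ of the bridge, or common edge, of $\ell_0$ and $f\ell_0$. Every double coset $\langle w\rangle f\langle w\rangle$ other than $\langle w\rangle$ contains a short element. By Theorem \ref{coef}(i),(iii), there is a constant $0<c<1$, depending on $h$, such that
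\begin{equation}\label{lower}
|\xi^*f\xi'|\geq c|\Lambda|^{|f|}
\end{equation}
for all short $f$, all $\xi^*\in\{u^*_{-\sigma},v^*_{-\sigma}\}$ and all $\xi'\in\{u_\sigma,v_\sigma\}$.

We call a nonzero vector $z$ \emph{$\sigma$-good} if
\[
\min\big(|u^*_\sigma z|,\,|v^*_\sigma z|\big)\geq c\|z\|\qquad\text{and}\qquad s_\sigma(z)\in S_\sigma.
\]
After decreasing $c$, we may assume that some vector of the form $u_+\pi^m+v_+$ is $+$-good.

\medskip
\noindent\textbf{Step 3.} Put $\widehat P_\sigma=P_\sigma$ in Case A and $\widehat P_\sigma=P_\sigma+Q_\sigma$ in Case B, and let
\[
t_0=\pi^{-1}\widehat P_++\pi\widehat P_-+(1-\widehat P_+-\widehat P_-).
\]
This is a polynomial in $w$. In Case A it lies in $G$. In Case B the adjoint of $\widehat P_\sigma$ is $\widehat P_{-\sigma}$, so $t_0$ is the value at $\pi$ of a cocharacter of the isometry group. In both cases a positive power of $t_0^E$ lies in $G$. By Lemma \ref{lattice}(b), $\Gamma$ contains elements
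\[
t=t_0^n\zeta
\]
with $\zeta$ commuting with $w$, where $n$ is an arbitrarily large multiple of $E$ and $\zeta$ is arbitrarily close to $1$.

Let $n'=0$ in Case A and $n'=n$ in Case B. For $i\in\Z$ put
\[
\Pi_{\sigma,i}=w^i\big(\pi^{-n}P_\sigma+\pi^{-n'}Q_\sigma\big),\qquad M_i=\max\big(q^n|\Lambda|^{6i},\;q^{n'}|\Lambda|^{-6i}\big).
\]
Then $\|\Pi_{\sigma,i}\|\leq M_i$, and
\begin{equation}\label{M}
M_i\geq q^{n/4}|\Lambda|^{3|i|}.
\end{equation}
This is clear for $i\geq0$. For $i<0$, take the geometric mean of the two entries of the maximum with weights $1/4$ and $3/4$.

We claim that $t$ can be chosen so that $c^2q^{n/4}\geq q$ and
\begin{equation}\label{approx}
\|t^{\sigma}w^i-\Pi_{\sigma,i}\|<c^2M_i\qquad\text{for all }\sigma\text{ and }i,
\end{equation}
where $t^\sigma$ means $t^{\pm1}$. We have $t_0^{\sigma n}w^i-\Pi_{\sigma,i}=w^iZ$, where
\[
Z=1-P_\sigma-Q_\sigma+(\pi^n-1)\widehat P_{-\sigma},\qquad\|Z\|\leq1.
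\]
If $i\geq0$, or if we are in Case B, then $\|w^iZ\|\leq|\Lambda|^{6|i|}\leq q^{-n}M_i$.

In Case A we have $Z=(1-Q_+)Z$. By Theorem \ref{coef}(ii) there is $i_0$, independent of $n$, such that $\|w^iZ\|<c^2|\Lambda|^{-6i}\leq c^2M_i$ for $i\leq-i_0$. For the finitely many $i$ with $-i_0<i<0$, the norm $\|w^iZ\|$ is bounded independently of $n$, while $M_i\to\infty$ as $n\to\infty$.

So \eqref{approx} holds with $t_0^n$ in place of $t$ once $n$ is large. It remains true for $t$ if $\|\zeta^{\pm1}-1\|<c^2$. This proves the claim, and we fix such a $t$.

\medskip
\noindent\textbf{Step 4.} We first treat one syllable.

\begin{lemma}\label{syllable}
If $z$ is $\sigma$-good, $f$ is short and $i\in\Z$, then $z'=ft^\sigma w^iz$ is $(-\sigma)$-good and
\[
\|z'\|\geq q\,|\Lambda|^{|f|+3|i|}\,\|z\|.
\]
\end{lemma}
\begin{proof}
Write $\bar z=\Pi_{\sigma,i}z=u_\sigma\alpha+v_\sigma\beta$. Then
\[
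|\alpha|=q^n|\Lambda|^{6i}|u_\sigma^*z|,\qquad|\beta|=q^{n'}|\Lambda|^{-6i}|v^*_\sigma z|.
\]
Since $E$ divides $n-n'+12ih$, we have $s_\sigma(\bar z)=s_\sigma(z)$. Moreover the number $H=\max(|\alpha|,|\beta|)$ is at least $cM_i\|z\|$. By \eqref{approx},
\[
\|t^\sigma w^iz-\bar z\|<cH,\qquad\text{so}\qquad\|z'-f\bar z\|<c|\Lambda|^{|f|}H.
\]
Let $\xi^*\in\{u^*_{-\sigma},v^*_{-\sigma}\}$. By \eqref{nocancel} and \eqref{lower}, $|\xi^*f\bar z|\geq c|\Lambda|^{|f|}H$. The ultrametric inequality therefore gives $|\xi^*z'|=|\xi^*f\bar z|$. Hence
\[
s_{-\sigma}(z')=s_{-\sigma}(f\bar z)\in S_{-\sigma}.
\]
Since also $\|z'\|\leq|\Lambda|^{|f|}H$, the vector $z'$ is $(-\sigma)$-good. Finally
\[
\|z'\|\geq c|\Lambda|^{|f|}H\geq c^2|\Lambda|^{|f|}M_i\|z\|,
\]
and the estimate follows from \eqref{M} and $c^2q^{n/4}\geq q$.
\end{proof}

Let $\gamma\in\pi_1(S_2)$. Its normal form in the amalgam gives
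\[
\Phi_t(\gamma)=f_0\,(tf_1t^{-1})\,f_2\cdots(tf_{m-1}t^{-1})\,f_m,
\]
where $m\geq0$ is even and $f_l\notin\langle w\rangle$ for $0<l<m$. We may also assume $f_0,f_m\notin\langle w\rangle$, after multiplying $\gamma$ on either side by a fixed element of $F$. This changes both sides of \eqref{growth} by a bounded amount.

Write each $f_l$ as a short element $f_l'$ multiplied on both sides by powers of $w$, and fix one more short element $f$. For suitable integers $i_l$,
\[
f\,t^{-1}\Phi_t(\gamma)\,t=(f\,t^{-1}w^{i_0})(f_0'\,t\,w^{i_1})(f_1'\,t^{-1}w^{i_2})\cdots(f_m'\,t\,w^{i_{m+1}}).
\]
The exponents of $t$ alternate. Starting with a $+$-good vector, we apply Lemma \ref{syllable} to the factors from right to left and obtain
\[
\log\|f\,t^{-1}\Phi_t(\gamma)\,t\|\geq m+2+h\sum_l|f_l'|+3h\sum_l|i_l|.
\]
The right side is at least a fixed positive multiple of $|\gamma|$. This proves \eqref{growth}.

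By \eqref{growth} the kernel of $\Phi_t$ is finite. It is therefore trivial, as $\pi_1(S_2)$ is torsion free. The group $\Gamma$ is finitely generated, and $\log\|\cdot\|$ is bounded above by a multiple of its word length. Hence the image is undistorted.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2} (Part II)}\label{part2}

It remains to find an admissible triple in a given lattice. We first find one in $G$.

\begin{lemma}\label{model}
There are a frame and elements $g_j(h)\in G$, defined for all positive multiples $h$ of some even integer, such that $\pi^hg_j(h)\to Y_j$ and $\pi^hg_j(h)^{-1}\to\epsilon Y_j$ as $h\to\infty$.
\end{lemma}
\begin{proof}
\emph{Case A.} By the choice of $\rho$ there is a nonzero $z\in k^3$ with $(L+R)z=0$. Identify $V$ with
\[
\big((D^3\oplus D^3\oplus D^3)/(z,z,z)D\big)\oplus D^{d-8}.
\]
Let $\iota_j$ be induced by the inclusion of the $j$th copy of $D^3$. Put $\kappa_j(z_1,z_2,z_3)=Lz_{j+1}+Rz_{j-1}$, and let $\kappa_j$ vanish on $D^{d-8}$. These maps are well defined and satisfy \eqref{frame}. Since $Y_j^2=0$, the element $g_j(h)=1+\pi^{-h}Y_j$ lies in $G$ and has inverse $1-\pi^{-h}Y_j$.

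\emph{Case B.} We regard a linear map $D^9\to V$ as a row $x$ of nine vectors, and write $B(x,y)$ for the Gram matrix of two rows. As the Witt index is at least $18$, there are rows $x_1,x_2,x_1',x_2'$ with
\[
B(x_i,x_j)=B(x_i',x_j')=0,\qquad B(x_i,x_j')=\delta_{ij}I.
\]
Let $J$ be the matrix that exchanges the factors of $k^3\otimes k^3$. Put $X=JL$ and
\[
\iota_1=x_1,\qquad\iota_2=x_2+x_1'X,\qquad\iota_3=\epsilon x_1'X^{\top}+x_2'X,\qquad\kappa_j=J\,B(\iota_j,\cdot\,).
\]
Each $\iota_j$ is injective with totally isotropic image, and $B(\iota_j,\iota_{j+1})=X$ for every $j$. Hence $\kappa_j\iota_{j+1}=L$ and $\kappa_{j+1}\iota_j=\epsilon JL^\top J=\epsilon R$. So this is a frame.

Fix $j$ and put $x=\iota_j$. Choose a totally isotropic row $x'$ with $B(x,x')=I$, and let $V'$ be the orthogonal complement of the span of $x$ and $x'$. Then $Y_jx'=xJ$, and $Y_j$ vanishes on $x$ and on $V'$. Let $\phi$ be the isometry given by
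\[
\phi x'=xJ,\qquad\phi x=\epsilon x'J,\qquad\phi|_{V'}=1.
\]
It need not lie in $G$, but we can correct it on $V'$. This space has Witt index at least $9$, so it contains a second pair $y,y'$ like $x,x'$. Let $\psi$ send $(x,y,x',y')$ to $(y,-x,y',-x')$ and fix the orthogonal complement of these rows. It belongs to a copy of $\SL_2(k)$ generated by unipotent isometries, so $\psi\in G$. Since $G$ is normal, $\phi'=\phi\psi\phi^{-1}\psi^{-1}$ lies in $G$. It agrees with $\phi$ on $x$ and $x'$, and it preserves $V'$.

Let $\chi(a)$ multiply $x$ by $a$ and $x'$ by $a^{-1}$, and fix $V'$. For all multiples $h$ of a suitable even integer, $g_j(h)=\chi(\pi^{-h})\phi'$ lies in $G$. We have
\[
g_j(h)x'=\pi^{-h}xJ,\qquad g_j(h)^{-1}x'=\epsilon\pi^{-h}xJ,
\]
while $g_j(h)^{\pm1}$ remain bounded on $x$ and on $V'$. The two limits follow.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
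Let $\Gamma$ be a uniform lattice in a group $G$ as in Case A or B. Take the frame of Lemma \ref{model} and the constant $\delta$ of Theorem \ref{coef}. The set $K=\{g\in G:\|g-1\|<\delta\}$ is a compact open subgroup.

For large $h$ the triple $(g_j(h))$ is $(\delta,h)$-admissible. As $Y_j\neq0$, the elements $g_j(h)$ leave every compact set. So, for large $h$, Lemma \ref{lattice}(a) provides
\[
g_j\in\Gamma\cap Kg_j(h)K\qquad(j=1,2,3).
\]
Multiplication by $K$ on either side preserves \eqref{adm}. Thus $(g_1,g_2,g_3)$ is admissible, and Theorem \ref{double} applies. This proves Theorem \ref{main2} for $\SL_d(D)$.

A uniform lattice in $\PGL_d(k)$ is finitely generated, so its image in $k^\times/(k^\times)^d$ is finite. A subgroup of finite index therefore lies in the image of $\SL_d(k)$, and its preimage is a uniform lattice there. A surface subgroup of the preimage meets the finite center trivially. This finishes Theorem \ref{main2}.

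Now let $\mathbf{G}$ be as in Theorem \ref{main1}. Every lattice in $\mathbf{G}(k)$ is uniform \cite{Ta}, and it is virtually torsion free by Selberg's lemma. Since the $k$-rank exceeds $8$, the group is of classical type. By the classification \cite{Ti}, it is isogenous either to $\SL_d(D)$ with $d\geq19$, or to the special isometry group of an $\epsilon$-hermitian form of Witt index at least $18$. On $k$-points an isogeny has finite kernel and open image of finite index. Hence a finite index subgroup of the lattice is isomorphic to a uniform lattice in a group of Case A or B, and the result follows.
\end{proof}

\section{Proof of Theorem \ref{coef}}\label{comp}

We begin with the valuations of products of the turn matrices.

\begin{lemma}\label{words}
Let $T$ be a product, possibly empty, of the matrices $L_0$ and $R_0$. Then
\[
\val(p^\top Tp)=0,\qquad\val(p^\top Te_\sigma)=\val(e_\sigma^\top Tp)=\mu_\sigma.
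\]
Moreover, $\val(e_{-\sigma}^\top Te_\sigma)$ equals $7$ if $T$ has exactly one factor $R_0$, and equals $20$ if it has at least two.
\end{lemma}
\begin{proof}
The vectors $\tau^{-m}R_0^me_0$ converge to a unit multiple of $p$. It therefore suffices to prove the first formulas with $e_0$ in place of $p$, for products having at least one factor $R_0$.

An entry of $T$ is a sum over walks on the states $0,+,-$, with one step for each factor. We call the valuation of a term the cost of its walk. A factor $L_0$ keeps the state, at no cost. A factor $R_0$ allows the following steps:
\[
0\to0\ \text{ (cost $0$)},\qquad 0\leftrightarrow+\ \text{ (cost $9$)},\qquad 0\leftrightarrow-\ \text{ (cost $11$)},\qquad +\leftrightarrow-\ \text{ (cost $7$)}.
\]
In each case we exhibit a unique cheapest walk, whose cost is then the valuation.

From $0$ to $0$, only the constant walk has cost zero. From $\sigma$ to $0$, the walk that moves to $0$ at the first factor $R_0$ and stays there costs $\mu_\sigma\leq11$. Every other walk costs at least $7+9=16$. Transposition gives the case from $0$ to $\sigma$.

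Finally consider walks from $\sigma$ to $-\sigma$. With one factor $R_0$ there is only one, of cost $7$. With at least two such factors, the walk that moves to $0$ at the first and leaves $0$ at the last costs $9+11=20$. By the preceding paragraph, every other walk through $0$ costs more. A walk avoiding $0$ changes sign at every factor $R_0$. It needs an odd number of them, hence at least three, and so it costs at least $21$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coef}]
Suppose that the line $\ell$ enters $x$ along the label $j-1$ and leaves along the label $j$. Let $x^+$ and $x^-$ be the vertices six steps ahead of and behind $x$ on $\ell$. Put
\[
W=\Lambda^{-6}g(x,x^+),\qquad W'=\Lambda^{-6}g(x,x^-).
\]
These are $\Lambda^{-6}w$ and $\Lambda^{-6}w^{-1}$ when $(\ell,x)=(\ell_0,x_0)$. By \eqref{adm} and \eqref{frame}, they lie within $\delta$ of
\[
W_0=\epsilon\,\iota_jL^5\kappa_{j-1},\qquad W_0'=\epsilon\,\iota_{j-1}(\pm R)^5\kappa_j,
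\]
which do not depend on $h$.

The nonzero eigenvalues of $W_0$ and $W_0'$ are those of $\epsilon L^6$ and $\epsilon R^6$, with the same multiplicities. So the eigenvalue belonging to $a_\sigma$ gives a $D$-line on which $W_0$ is scalar, with an invariant complement. The same holds for $b_\sigma$ and $W_0'$. The corresponding vectors and, up to units, the dual forms are
\begin{equation}\label{limit}
u_\sigma=\iota_ja_\sigma,\qquad u_\sigma^*=a_\sigma^\top\kappa_{j-1},\qquad v_\sigma=\iota_{j-1}b_\sigma,\qquad v_\sigma^*=b_\sigma^\top\kappa_j.
\end{equation}

Fix a small disc around each of these eigenvalues, containing no other eigenvalue. By Hensel's lemma applied to the characteristic polynomial over $k$, an operator close to $W_0$ or $W'_0$ has a spectral projection for each disc. It is a polynomial in the operator with coefficients in $k$, and it varies continuously. Its image is thus again a $D$-line.

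We define $u_\sigma(\ell,x)$ and $v_\sigma(\ell,x)$ by applying these projections, for $W$ and $W'$, to the vectors in \eqref{limit}. We define the forms so that the projections are $u_\sigma u^*_\sigma$ and $v_\sigma v^*_\sigma$. There are only six orbits of pairs $(\ell,x)$. We may therefore choose $\delta<q^{-30}$ so small that all these vectors and forms lie within $q^{-30}$ of \eqref{limit}, up to units. In particular they have norm at most $1$.

\smallskip
(i) The element $g(x,y)$ conjugates the operators $W,W'$ at $y$ to those at $x$, and so it conjugates their spectral projections. Thus $\Lambda^{-1}g(x,y)u_\sigma(\ell,y)$ is a multiple of $u_\sigma(\ell,x)$. The factor is a unit, since
\[
Y_j\iota_{j+1}a_\sigma=\iota_jLa_\sigma
\]
and $a_\sigma$ has a unit eigenvalue. The formula for $u^*_\sigma$ follows from the conjugacy of the projections. The formulas for $v_\sigma$ and $v_\sigma^*$ are obtained in the same way from $\Lambda^{-1}g(y,x)$.

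\smallskip
(ii) The operators $P_\sigma$ and $Q_\sigma$ are spectral projections of $w$. The first belong to eigenvalues of absolute value $|\Lambda|^6$, and the second to eigenvalues of absolute value $|\Lambda|^{-6}$. Distinct ones belong to disjoint parts of the spectrum.

In Case A we have $b_+=b_-$, and all other eigenvalues of $W_0'$ have absolute value less than $1$. For small $\delta$ the same is true of $W'$, so $W'^m(1-Q_+)\to0$.

In Case B, taking adjoints is $k$-linear and sends $W$ to $W'$. It sends the spectral projection of $W$ for a disc to that of $W'$ for the same disc. Both $a_\sigma$ and $b_{-\sigma}$ have eigenvalue $\tau\lambda_\sigma$, so the adjoint of $P_\sigma$ is $Q_{-\sigma}$.

\smallskip
(iii) Let $j_1,\dots,j_m$ be the labels along the geodesic from $x$ to $y$. Let $j_0$ be the index of the map $\kappa$ that appears in the form at $x$, and $j_{m+1}$ the index of the map $\iota$ that appears in the vector at $y$, as in \eqref{limit}. All operators involved have norm at most $1$, so errors do not accumulate in a product. Therefore the coefficient in (iii), divided by $\Lambda^m$, is congruent modulo $\pi^{30}$ to a unit multiple of
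\begin{equation}\label{entry}
c_{-\sigma}^\top\,T_0T_1\cdots T_m\,c'_\sigma,\qquad T_l=\kappa_{j_l}\iota_{j_{l+1}}.
\end{equation}
Here $c$ is $a$ or $b$ according as $\xi$ is $u$ or $v$, and likewise for $c'$ and $\xi'$. In all the configurations of (iii) consecutive indices are distinct, so each $T_l$ is $L$ or $\pm R$.

In Case A we apply Lemma \ref{words} directly. In Case B the product in \eqref{entry} is $\pm T\otimes T'$, where $T'$ is obtained from the word $T$ by exchanging $L_0$ and $R_0$, and we apply the lemma to both factors. The resulting valuation of \eqref{entry} is:
\begin{itemize}
\item $\mu_{-\sigma}+\nu_\sigma$ for $(\xi,\xi')=(u,v)$, and $\nu_{-\sigma}+\mu_\sigma$ for $(v,u)$;
\item $\mu_++\mu_-$ for $(u,u)$ if $R$ occurs at least twice, and $\mu_++\mu_--N$ if it occurs once;
\item $\nu_++\nu_-$ for $(v,v)$ if $L$ occurs at least twice, and $\nu_++\nu_--N'$ if it occurs once.
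\end{itemize}
All these numbers are less than $30$, so they are also the valuations of the true coefficients divided by $\Lambda^m$.

Suppose that the lines are disjoint. Then $m\geq1$, and at each end of the bridge its label is the one not used by the line. By \eqref{limit}, $T_0$ and $T_m$ are both $\pm R$ for the pair $(u,u)$, and both $L$ for the pair $(v,v)$. Hence all four brackets equal $hm$.

Suppose that the lines share an edge labeled $j$. Then $\ell'$ enters $y_0$ along $j-1$ and leaves $y_1$ along $j+1$, while $\ell$ enters $y_1$ along $j-1$ and leaves $y_0$ along $j+1$. For $[u,u]_{y_1,y_1}$ the only factor is $\kappa_{j-1}\iota_{j+1}=\pm R$, which gives $N$. For $[v,v]_{y_0,y_0}$ the only factor is $\kappa_{j+1}\iota_{j-1}=L$, which gives $N'$. For the two mixed brackets $m=1$ and the indices are $(j-1,j,j-1)$ and $(j+1,j,j+1)$, so both equal $h$. This proves (iii).
\end{proof}

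\section{Final Remark}
Theorems \ref{main1} and \ref{main2} leave Question \ref{q1} open in small rank and, in positive characteristic, for groups other than the inner forms of type $A$. They also say nothing about the non-uniform lattices that exist in positive characteristic, since Lemma \ref{lattice}(b) uses compactness. The bounds $8$ and $18$ are the dimension and the Witt index needed for our frames, and we have no reason to think that they are optimal.

The construction does need three independent leading directions for $w$, namely $e_+$ and $e_-$, which are separated by $t$, and $e_0$, through which the cheapest walks of Lemma \ref{words} pass. There is no room for these in the smallest case, which therefore seems to require a different idea:

\begin{question}
Does every uniform lattice in $\SL_3(k)$ contain a surface group?
\end{question}

\end{document}
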